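\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,bm,url}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\clB}{\mathcal B}
\newcommand{\clK}{\mathcal K}
\newcommand{\defi}[1]{\textsf{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[theorem]{Notations/Remarks}
\newtheorem{recipe}[theorem]{Recipe}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Diophantine sets and isomorphism types\\ of real function fields}
\author{Claude}
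\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the subsets of $\R^n$ which are Diophantine in the field $\R(x,y)$, and the subsets on which a family of real function fields can be isomorphic to a fixed field. Both classes consist exactly of the countable unions of semialgebraic sets defined over a common finitely generated field. With rational coefficients one obtains exactly the recursively enumerable unions. In particular, the real algebraic numbers are Diophantine in $\R(x,y)$, and there is a one-parameter family over $\Q$ whose members are isomorphic to a fixed field precisely at the algebraic values of the parameter.
\end{abstract}

\maketitle

\section{Introduction}

A subset of a power $F^n$ of a field $F$ is \defi{Diophantine} if it is defined by an existential formula of the language of fields, with parameters in $F$. By a \defi{real function field} we mean the function field of a geometrically integral variety over $\R$. A \defi{family} $(\clK_s)_{s\in\R^n}$ of such fields is given by finitely many polynomials in $\R[s_1,\dots,s_n,X_1,\dots,X_l]$ which, for each $s\in\R^n$, define a geometrically integral affine variety with function field $\clK_s$. Isomorphisms between real function fields are automatically $\R$-linear (see Section~5), so that classifying these fields is the birational classification of real varieties. This paper answers two questions:
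\begin{itemize}
\item[-] Which subsets of $\R^n$ are Diophantine in $\R(x,y)$?
\item[-] Which subsets of $\R^n$ have the form $\{s\mid \clK_s\cong L\}$ for a family $(\clK_s)$ and a field $L$?
\end{itemize}

Both come from the first-order theory of function fields. Extending the work of \textsc{Rumely} [Ru] on global fields, \textsc{Pop} [P] showed that one sentence determines the isomorphism type of a finitely generated field of characteristic $\neq2$; see also \textsc{Dittmann--Pop} [D-P]. The introduction of [P] names two further directions: function fields over large fields such as $\R$, and the complexity of definitions, which at the existential level leads to Hilbert's Tenth Problem.

On the first question, \textsc{Denef} [De] proved that $\Z$ is Diophantine in $\R(t)$. With the theorem of Davis--Putnam--Robinson--Matiyasevich (DPRM), this defines recursively enumerable unions of members of \emph{one} semialgebraic family, hence of sets of bounded degree. In polynomial rings over number fields, where polynomials of unbounded degree are at one's disposal, all recursively enumerable sets are Diophantine, see \textsc{Demeyer} [Dm]. The same has just been announced for $\mathbb F_q(t)$ by \textsc{Fehm} [Fe], through an existential definition of $\mathbb F_q[t]$. Over $\R$ that route is closed, because $\R[t]$ is not Diophantine in $\R(t)$ by \textsc{Koll\'ar} [Ko]. For recent existential definitions of valuations see [BDD], [Da].

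On the second question, birational types specialize in smooth proper families by \textsc{Kontsevich--Tschinkel} [K-T], and they can vary in such families even when some fibers are rational, by \textsc{Hassett--Pirutka--Tschinkel} [HPT]. Over uncountable algebraically closed fields, a family with pairwise birational fibers is birationally isotrivial, see [BBB]. We know of no earlier description of the loci which actually occur.

Call $\Sigma\subset\R^n$ \defi{$\sigma$-semialgebraic} if it is a countable union of semialgebraic sets, all defined over one finitely generated subfield of $\R$. Call it \defi{listable} if it is the union of a computable sequence of semialgebraic sets defined over $\Q$. Bounding degrees shows at once that the sets in both questions are $\sigma$-semialgebraic. We prove that there is no other restriction.

\begin{maintheo}
For a subset $\Sigma\subset\R^n$ the following are equivalent:
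\begin{itemize}
\item[\rm i)] $\Sigma$ is $\sigma$-semialgebraic.
\item[\rm ii)] $\Sigma$ is Diophantine in $\R(x,y)$.
\item[\rm iii)] There are a family $(\clK_s)_{s\in\R^n}$ and a real function field $L$ with $\Sigma=\{s\mid\clK_s\cong L\}$.
\end{itemize}
Moreover, $\Sigma$ is listable iff {\rm ii)} holds with parameters in $\Q(x,y)$, iff {\rm iii)} holds with a family and a field $L$ defined over $\Q$.
\end{maintheo}

The $\sigma$-semialgebraic sets are the halting sets of the real machines of \textsc{Blum--Shub--Smale} [BSS], see \textsc{Michaux} [Mi]. Thus i) $\Leftrightarrow$ ii) is a DPRM theorem for computation over $\R$. The Main Theorem is proved in Section~5. Its technical core is the following homogeneous form of i) $\Rightarrow$ ii), proved in Section~4.

\begin{theorem}\label{quadthm}
There is an abelian surface $A_0$ over $\Q$ with the following property. Let $F=\R(A_0)$ or $F=\R(x,y)$, and let $\Sigma\subset\R^n$ be $\sigma$-semialgebraic. Then there is a finite system $\bm q$ of quadratic forms with coefficients in $F[s_1,\dots,s_n]$ such that for all $s\in\R^n$:
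\[
s\in\Sigma\quad\Longleftrightarrow\quad \bm q_s \text{ has a non-trivial zero over } F.
\]
If $\Sigma$ is listable, the coefficients can be taken in $\Q(A_0)[s]$, respectively in $\Q(x,y)[s]$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[\rm1)] The field of real algebraic numbers is Diophantine in $\R(x,y)$.
\item[\rm2)] There are a family $(\clK_s)_{s\in\R}$ and a field $L$, defined over $\Q$, such that $\clK_s\cong L$ if and only if $s$ is algebraic.
\item[\rm3)] Every subset of $\Q$ is the locus $\{s\mid\clK_s\cong L\}$ of some family. Every recursively enumerable subset occurs for a family and a field $L$ defined over $\Q$.
\end{itemize}
\end{corollary}

We add three remarks.

First, on the method. A computation of unbounded length is recorded in a few bounded rational functions on a real torus. An elliptic curve supplies a grid of arbitrarily many circles on the torus. The functions are forced to be constant along each circle, and their values are the successive states of the computation. The use of elliptic curves and sums of squares goes back to [De], that of two independent points to \textsc{Kim--Roush} [K-R], and that of isogenies to \textsc{Duret} [Du]. The passage to homogeneous equations follows the pattern of R.~M.~Robinson's argument over $\Q$, see [Ma], Ch.~7. Section~4, B) combines Springer's valuation argument for quadratic forms with the classical projection of an intersection of quadrics from a linear subspace.

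Second, part 3) of Corollary~\ref{cor} shows that birational equivalence over $\R$ is undecidable already inside one family defined over $\Q$; compare the questions in [Po].

Third, on what is not achieved. The proofs use the ordering of $\R$ throughout, and our fields $\clK_s$ all become isomorphic over $\C$ (Remark~\ref{complex}). We therefore prove nothing about algebraically closed constant fields. In particular, we do not settle whether $\C(t)$ is decidable or defines its prime divisors; see [D-F] for recent progress on that field. We also do not know whether $\R(x,y)$ can be replaced by $\R(t)$ in ii).

\section{Bounded functions on a real abelian surface}

\noindent A) \emph{Notations and general facts}

\begin{notations}\label{nota}
\
\begin{itemize}
\item[1)] For real $d<0$ let $E_d$ be the elliptic curve with affine model
\[
u^2+v^2=1+d\,u^2v^2
\]
and origin $O=(0,1)$, see [B-L]. Its $j$-invariant is $16(1+14d+d^2)^3/\big(d(1-d)^4\big)$. The points at infinity require $\sqrt d$. Hence over a formally real extension of $\R$ all points are affine, and they satisfy $u^2+v^2\le1$ in every ordering. One has $-(u,v)=(-u,v)$ and
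\[
(u,v)+(u',v')=\Big(\frac{uv'+vu'}{1+d\,uu'vv'},\ \frac{vv'-uu'}{1-d\,uu'vv'}\Big),
\]
where the denominators never vanish over such a field. The real locus $E_d(\R)$ is connected, hence isomorphic to $\R/\Z$ as a Lie group. Its only point of order two is $(0,-1)$, and translation by this point is $(u,v)\mapsto(-u,-v)$.

\item[2)] Put $E:=E_{-1}$ and $\delta(u,v):=1-v$. On $E(\R)$ the function $\delta$ is non-negative and vanishes only at $O$, to order exactly two, since $1-v^2=u^2(1+v^2)$. So $\delta(P)$ lies between two positive multiples of ${\rm dist}(P,O)^2$.

\item[3)] Put $K:=\R(E\times E)$ and $\T:=E(\R)\times E(\R)$, and let $P_i=(u_i,v_i)\in E(K)$, $i=1,2$, be the two projections. An endomorphism of $E$ defined over $\R$ acts on the tangent space by a real number, so it is an integer. Rational maps of abelian varieties are homomorphisms up to translation, hence
\[
E(K)=E(\R)\oplus\Z P_1\oplus\Z P_2 .
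\]

\item[4)] The quartic $a^4+b^4=1$ has genus three. It admits no non-constant map from a curve of genus $\le1$, and therefore none from $E\times E$. Thus the first coordinates of its $K$-points are exactly the real numbers in $[-1,1]$.

\item[5)] Let $\iota$ be the involution of $K$ which changes the signs of $u_1,v_1$ and fixes $u_2,v_2$. Its fixed field is $K_0=\R(A_0)$, where $A_0:=\big(E/\langle(0,-1)\rangle\big)\times E$. One has $K=K_0\oplus K_0u_1$. The field $K_0$ is finite over $\R(x,y)$, where $x:=v_1^2$ and $y:=v_2$.

\item[6)] Let $\clB\subset K$ be the ring of functions which are bounded on the dense subset of $\T$ where they are regular. For $f,w\in\clB$ write
\[
f\prec w\quad:\Longleftrightarrow\quad f^2=wH\ \text{ for some } H\in\clB .
\]
Suppose that $f,w$ are regular on all of $\T$, that $f$ vanishes on the zero set $Z\ne\T$ of $w$, and that $w\ge c\cdot{\rm dist}(\,\cdot\,,Z)^2$ for some $c>0$. Then $f\prec w$, because $f$ is Lipschitz.

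\item[7)] We use the theorems of Artin and Pfister in the following form ([BCR], Ch.~6, and [Pf]): an element of $K$ which is non-negative on $\T$ wherever it is regular is a sum of four squares in $K$.
\end{itemize}
\end{notations}

\noindent B) \emph{Functions which are constant along circles}

\smallskip
Let finitely many elements of $\clB$ be given. By elimination of indeterminacy, there is a composition $Y\to E\times E$ of blow-ups at closed points such that each of them defines a morphism $Y\to\PP^1$. We call $Y$ \defi{adapted} to these elements, and denote the map on real points by $\pi:Y(\R)\to\T$. Since $Y$ is smooth, every non-empty Zariski open set is dense in $Y(\R)$. Hence the given elements are finite and continuous on $Y(\R)$. In particular, if $f^2=wH$ and $Y$ is adapted to $f,w,H$, then $f$ vanishes at every point of $Y(\R)$ at which $w$ does.

Blowing up a non-real point does not change the real locus, while blowing up a real point replaces it by a circle. By induction, $\pi$ is surjective, and each fiber is either a point or a connected finite union of real loci of exceptional curves isomorphic to $\PP^1_\R$.

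\begin{keylemma}\label{key}
Let $Y$ be adapted to $A,B\in\clB$. Let $\ell\subset\T$ be one of the circles $\{P\}\times E(\R)$ or $E(\R)\times\{P\}$, with $P\in E(\R)$. If $A^4+B^4=1$ on $\pi^{-1}(\ell)$, then $A$ is constant on $\pi^{-1}(\ell)$.
\end{keylemma}

\begin{proof}
Let $D\cong E$ be the strict transform of $\{P\}\times E$, respectively of $E\times\{P\}$. Let $C$ be either $D$ or one of the real exceptional curves above a point of $\ell$. The functions $A,B$ are finite on $C(\R)$, so they restrict to rational functions on $C$. These satisfy $A^4+B^4=1$ on the infinite set $C(\R)$, hence identically. As $C$ has genus $\le1$, the function $A$ is constant on $C$.

It follows that $A$ takes finitely many values on each fiber of $\pi$ above $\ell$. The fiber is connected, so $A$ is constant on it. Finally, each of these fibers meets $D(\R)$.
\end{proof}

\noindent C) \emph{Small non-zero constants}

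\smallskip
The next lemma produces arbitrarily small non-zero constants without using an inequation. This will allow us to pass to homogeneous equations.

\begin{lemma}\label{small}
Consider the following conditions on $(a,b,U,V)\in K^4$:
\begin{equation}\label{eps}
a^4+b^4=1,\qquad U^2+V^2=1+(a^2-2)U^2V^2,\qquad \iota U=-U,\qquad \iota V=-V .
\end{equation}
Every solution has $a\in\R^\times$, and its four entries are bounded by $1$ in absolute value on $\T$. There are solutions with $|a|$ arbitrarily small.
\end{lemma}

\begin{proof}
By Notations/Remarks~\ref{nota},~4), we have $a,b\in[-1,1]$. So $d:=a^2-2<0$ and $(U,V)\in E_d(K)$, which gives the bounds. If $(U,V)$ were constant, the last two conditions would give $U=V=0$, which is not a point of $E_d$. Hence there is a non-constant map $E\times E\to E_d$, and $E_d$ is isogenous to $E$. Now $j(E)=1728$, so $E$ has complex multiplication, whereas $j(E_{-2})=97336/81$ is not an algebraic integer. Thus $d\neq-2$, i.e., $a\ne0$.

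For the existence, let $d<0$. Since $E_d(\R)$ is connected, $E_d$ is isomorphic over $\R$ to $\C/\Lambda_\lambda$ with the usual complex conjugation, where $\Lambda_\lambda=\Z+(\frac12+i\lambda)\Z$ and $\lambda=\lambda(d)>0$. The function $\lambda(d)$ is continuous, being a ratio of periods. It is not constant on any interval, because $j(E_d)$ is not. Put $\lambda_0:=\lambda(-1)$. The numbers $\lambda_0p/q$ with $p,q$ odd and positive are dense in $(0,\infty)$. So there are $d\in(-2,-1)$ arbitrarily close to $-2$ with $\lambda(d)=\lambda_0p/q$ for such $p,q$. Then
\[
p\,\big(\tfrac12+i\lambda_0\big)=q\,\big(\tfrac12+i\lambda(d)\big)+\tfrac{p-q}2 ,
\]
so $p\Lambda_{\lambda_0}\subset\Lambda_{\lambda(d)}$, with index $pq$. This gives an isogeny $\varphi:E\to E_d$ over $\R$ of odd degree. It maps $(0,-1)$ to the only real point of order two of $E_d$, which is $(0,-1)$. Therefore $(U,V):=\varphi(P_1)$ changes sign under $\iota$. Take $a:=\sqrt{d+2}$ and $b:=(1-a^4)^{1/4}$.
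\end{proof}

\section{Recording computations in bounded functions}

\noindent A) \emph{$\sigma$-semialgebraic sets and cycles}

\smallskip
The following is a variant of the description of halting sets in [BSS], [Mi]. We include a proof of the exact form we need.

\begin{lemma}\label{machine}
Let $\Sigma\subset\R^n$ be $\sigma$-semialgebraic. There are $r\ge1$ and a semialgebraic set $T\subset\R^n\times[-1,1]^r\times[-1,1]^r$ such that $s\in\Sigma$ if and only if there exist $N\ge1$ and $z_0,\dots,z_N\in[-1,1]^r$ with
\begin{equation}\label{cycle}
z_0=z_N=0,\qquad (s,z_i,z_{i+1})\in T\quad(0\le i<N).
\end{equation}
If $\Sigma$ is listable, then $T$ can be defined over $\Q$.
\end{lemma}

\begin{proof}
It suffices to find $T\subset\R^n\times\R^r\times\R^r$. Indeed, one can then apply the semialgebraic bijection $z\mapsto z/(1+|z|)$ from $\R$ onto $(-1,1)$ to all state coordinates.

Let the pieces of $\Sigma$ be defined over $\Q(\gamma_1,\dots,\gamma_l)$, with $l=0$ in the listable case. After decomposing the pieces and clearing denominators, we have $\Sigma=\bigcup_{e\ge1}Z_e$, where $Z_e$ is given by finitely many conditions $p(s,\gamma)=0$ or $p(s,\gamma)>0$, with $p$ an integer polynomial. Consider the following finitely many instructions, acting on two real registers $\mu,\alpha$:
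\[
\mu:=1,\qquad\mu:=-\mu,\qquad\mu:=s_i\mu,\qquad\mu:=\gamma_j\mu,\qquad\alpha:=\alpha+\mu,
\]
\[
\text{``test $\alpha=0$''},\qquad\text{``test $\alpha>0$, then put $\alpha:=0$''}.
\]
An integer polynomial can be evaluated in $\alpha$ by adding up signed monomials. So there is a word $w_e$ in these instructions which, started at $\mu=\alpha=0$, passes all its tests exactly when $s\in Z_e$. Let $\omega$ be the infinite word $\#w_1\#w_2\#\cdots$, where $\#$ is a new letter. In the listable case $\omega$ can be chosen computable.

We claim that there are a point $p_0\in\R^c$, a semialgebraic map $S:\R^c\to\R^c$, and a map $o$ with semialgebraic fibers from $\R^c$ to the set of letters and a blank, such that $o(p_0),o(Sp_0),o(S^2p_0),\dots$ spells $\omega$ once the blanks are deleted. In general, take $c=1$ and identify the letters with the digits $1,\dots,b-2$ of a suitable base $b$. Let $p_0\in(0,1)$ have the expansion $0.\omega$. On $[0,1)$ let $o$ read the first digit, and put $S(p):=bp-\lfloor bp\rfloor$. If $\omega$ is computable, take instead a register machine which prints $\omega$, see [Mn]. Its configurations are points of $\N^c$, and its steps are increments, decrements and zero tests. Hence $p_0,S,o$ can then be defined over $\Q$.

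The states are now tuples $(q,p,\mu,\alpha)$, and $T$ consists of the following transitions:
\begin{itemize}
\item[-] From $0$, go to $(1,p_0,0,0)$.
\item[-] From $(1,p,0,0)$, go to $(1,Sp,0,0)$. If $o(p)=\#$, one may also go to $(2,Sp,0,0)$.
\item[-] From $(2,p,\mu,\alpha)$ with $o(p)$ a blank or an instruction, go to $(2,Sp,\mu',\alpha')$, where $(\mu',\alpha')$ is the result of the instruction. A blank changes nothing, and after a failed test there is no transition.
\item[-] From $(2,p,\mu,\alpha)$ with $o(p)=\#$, go to $0$.
\end{itemize}
A path leaving $0$ can return to $0$ exactly when some $w_e$ passes all its tests.
\end{proof}

Every semialgebraic set is the projection of a real algebraic set defined over the same field. So we may fix a polynomial $\Phi$, with rational coefficients in the listable case, such that
\[
(s,z,z')\in T\quad\Longleftrightarrow\quad\exists\,w\in\R^k:\ \Phi(s,z,z',w)=0 .
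\]

\noindent B) \emph{A criterion for $s$ to lie in $\Sigma$}

\smallskip
For $s\in\R^n$ consider the following conditions on points $\tau\in E(\R)$ and $Q,Q'\in E(K)$, and on tuples $A,B,A',B'\in\clB^r$ and $W\in\clB^k$. Here $j$ runs through $1,\dots,r$.
\begin{itemize}
\item[a)] $\delta(Q)\prec\delta(P_1)$, \quad $\delta(Q)\prec\delta(P_1-\tau)$, \quad $\delta(Q')\prec\delta(P_2)$, \quad $\delta(Q')\prec\delta(P_2-\tau)$.
\item[b)] $A_j^4+B_j^4-1\prec\delta(Q)$, \quad ${A'_j}^4+{B'_j}^4-1\prec\delta(Q')$.
\item[c)] $A_j\prec\delta(P_1)$, \quad $A_j-A'_j\prec\delta(P_1-P_2)$.
\item[d)] $\Phi(s,A,A',W)\prec\delta(Q)+\delta(P_2-P_1-\tau)$.
\end{itemize}

\begin{proposition}\label{crit}
In the above notation, the following are equivalent:
\begin{itemize}
\item[\rm i)] $s\in\Sigma$.
\item[\rm ii)] The conditions {\rm a)--d)} have a solution.
\end{itemize}
\end{proposition}

\begin{proof}
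To i) $\Rightarrow$ ii): Choose $z_0,\dots,z_N$ as in \eqref{cycle}, and $w_i$ with $\Phi(s,z_i,z_{i+1},w_i)=0$. Let $\tau\in E(\R)$ have order $N$, so that its multiples are all the real $N$-torsion points. Put $Q:=NP_1$ and $Q':=NP_2$. By interpolation there are tuples $\bm a,\bm b,\bm w$ of polynomials in $u,v$ such that for $0\le i<N$ one has
\[
\bm a(i\tau)=z_i,\qquad \bm b_j(i\tau)=(1-z_{ij}^4)^{1/4},\qquad \bm w(i\tau)=w_i .
\]
Since $z_N=z_0$, we also have $\bm a(N\tau)=z_N$. Put
\[
A:=\bm a(P_1),\quad B:=\bm b(P_1),\quad A':=\bm a(P_2),\quad B':=\bm b(P_2),\quad W:=\bm w(P_1).
\]
In each of the relations a)--d), both sides are regular on $\T$, and the left side vanishes on the zero set of the right side. For d), this zero set consists of the points $(i\tau,(i+1)\tau)$.

Identify $\T$ with $(\R/\Z)^2$. In a)--c) the right side is $\delta$ composed with an affine submersion $\T\to\R/\Z$. In d) it is $\delta+\delta$ composed with the finite covering $(P_1,P_2)\mapsto(NP_1,P_2-P_1-\tau)$. So each right side is at least a positive multiple of the squared distance to its zero set. All the relations now follow from Notations/Remarks~\ref{nota},~6).

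\smallskip
To ii) $\Rightarrow$ i): Let $Y$ be adapted to all the functions involved, including the functions $H$ implicit in the relations $\prec$. On $Y(\R)$ the left side of each relation vanishes wherever the right side does.

\underline{Step 1}. \emph{The grid.} Write $Q=\theta+mP_1+m_1P_2$ with $\theta\in E(\R)$ and $m,m_1\in\Z$. By a), $Q$ takes the value $O$ on $\{O\}\times E(\R)$. Hence $\theta=O$ and $m_1=0$. The second relation in a) then gives $m\tau=O$. In the same way, $Q'=m'P_2$ with $m'\tau=O$. Thus for every integer $i\geq0$, the function $\delta(Q)$ vanishes on $\ell_i:=\{i\tau\}\times E(\R)$, and $\delta(Q')$ vanishes on $\ell'_i:=E(\R)\times\{i\tau\}$.

\underline{Step 2}. \emph{The states.} By b) and Key Lemma~\ref{key}, the tuple $A$ takes a single value $z_i$ on $\pi^{-1}(\ell_i)$, and $A'$ takes a single value $z'_i$ on $\pi^{-1}(\ell'_i)$. The first relation in c) gives $z_0=0$. The second, evaluated at a point of $Y(\R)$ above $(i\tau,i\tau)$, gives $z_i=z'_i$. Evaluating d) at a point $y$ above $(i\tau,(i+1)\tau)$ gives $\Phi\big(s,z_i,z_{i+1},W(y)\big)=0$. Hence $(s,z_i,z_{i+1})\in T$ for all $i\ge0$.

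\underline{Step 3}. \emph{The path closes up.} If $m\neq0$, then $\ell_{|m|}=\ell_0$, so $z_{|m|}=z_0=0$. If $m=0$, then $\delta(Q)=0$, and b) says that $A_j^4+B_j^4=1$ in $K$. So $A$ is constant and $z_1=z_0=0$. In both cases \eqref{cycle} holds for some $N\ge1$, and $s\in\Sigma$.
\end{proof}

\begin{corollary}\label{bdd}
There are finitely many polynomials $f_i\in K[s_1,\dots,s_n,\xi_1,\dots,\xi_c]$ such that $s\in\R^n$ lies in $\Sigma$ if and only if the system $f_i(s,\xi)=0$ has a solution $\xi\in\clB^c$. If $\Sigma$ is listable, their coefficients can be taken in $\Q(E\times E)$.
\end{corollary}

\begin{proof}
The coordinates of points of $E(K)$ lie in $\clB$. Take as unknowns the coordinates of $\tau,Q,Q'$ and of the differences occurring in a)--d), the entries of $A,B,A',B',W$, and the functions $H$. The differences are determined by the addition formulas with their denominators cleared. The condition $\tau\in E(\R)$ says that $\tau\in E(K)$ and that $u(\tau)^4+b^4=1$ for one more unknown $b$, see Notations/Remarks~\ref{nota},~4).
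\end{proof}

\section{From bounded solutions to function fields}

\noindent A) \emph{Proof of Theorem~\ref{quadthm}}

\smallskip
Let the $f_i$ be as in Corollary~\ref{bdd}, and let $D\ge6$ bound their degrees in $\xi$. Consider the system $\mathcal S_s$ in the unknowns $\zeta=(a,b,U,V,\eta_1,\dots,\eta_c)$ which consists of \eqref{eps} and the polynomial equations
\[
a^Df_i(s,\eta/a)=0 .
\]
By Lemma~\ref{small} one has:
\begin{itemize}
\item[$(*)$] If $\mathcal S_s$ has a solution in $\clB$, then $s\in\Sigma$. Indeed, $a\in\R^\times$, so $\xi:=\eta/a$ lies in $\clB^c$.
\item[$(**)$] If $s\in\Sigma$, then $\mathcal S_s$ has a solution all of whose entries are bounded by $1$ on $\T$. Indeed, take a bounded solution $\xi$, a solution of \eqref{eps} with $|a|$ small enough, and $\eta:=a\xi$.
\end{itemize}

Introduce an unknown $\mu_\nu$ for each monomial $\zeta^\nu$ of degree $\le D$, and let $M_0$ be their number. Let $e_i$ be the exponent of the monomial $\zeta_i$. With four more unknowns $\sigma_1,\dots,\sigma_4$, consider the following equations over $K$:
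\begin{itemize}
\item[1)] $\mu_0\sum_\nu c_\nu\mu_\nu=0$ for each polynomial equation $\sum_\nu c_\nu\zeta^\nu=0$ of $\mathcal S_s$.
\item[2)] $\mu_0\,\mu_{\nu+e_i}=\mu_\nu\,\mu_{e_i}$ for all $i$ and all $\nu$ of degree $<D$.
\item[3)] $\mu_{e_i}\,\iota(\mu_0)+\iota(\mu_{e_i})\,\mu_0=0$ for the two indices $i$ with $\zeta_i=U$ and $\zeta_i=V$.
\item[4)] $\sum_{\nu\ne0}\mu_\nu^2+\sigma_1^2+\dots+\sigma_4^2=M_0\,\mu_0^2$.
\end{itemize}
Write all the unknowns in the basis $1,u_1$ of $K|K_0$. Then 1)--4) become a system $\bm q$ of quadratic forms with coefficients in $K_0[s]$.

Suppose that $\bm q_s$ has a non-trivial zero. Since $K$ is formally real, 4) gives $\mu_0\ne0$. Put $\zeta_i:=\mu_{e_i}/\mu_0$. Then $\zeta_i\in\clB$ by 4), and $\mu_\nu/\mu_0=\zeta^\nu$ by 2). By 1) and 3), the tuple $\zeta$ solves $\mathcal S_s$. Hence $s\in\Sigma$ by $(*)$.

Conversely, let $s\in\Sigma$. Take $\zeta$ as in $(**)$ and put $\mu_\nu:=\zeta^\nu$. Then 1)--3) hold. The function $M_0-\sum_{\nu\neq0}\mu_\nu^2$ is non-negative on $\T$, so it is a sum of four squares, and 4) can be solved as well.

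This proves the theorem for $F=K_0=\R(A_0)$. For $F=\R(x,y)$, expand the unknowns further in a basis of $\Q(A_0)|\Q(x,y)$, which is also a basis of $K_0|\R(x,y)$. In the listable case no real constants have been introduced at any step. \qed

\medskip
\noindent B) \emph{A variety which is rational exactly when $\bm q$ has a zero}

\begin{notations}\label{nota2}
Let $F$ be any field of characteristic zero, and let $\bm q=(q_1,\dots,q_r)$ be quadratic forms in $a$ variables over $F$, with $a,r\geq1$.
\begin{itemize}
\item[1)] Put $M:=3r+a$ and $F':=F(E^M)$. The $u$-coordinates $t_1,\dots,t_M$ of the factors are local parameters at the origin of $E^M$. Expansion at the origin embeds $F'$ into $F(\!(t_1)\!)\cdots(\!(t_M)\!)$. This gives a valuation $v$ of $F'$ which is trivial on $F$ and has residue field $F$. The positive elements $v(t_1),\dots,v(t_M)$ form a basis of its value group $\Z^M$.
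\item[2)] Rename the $t_l$ as $\theta_i,\rho_i,\rho'_i$ for $1\le i\le r$, and $\kappa_\nu$ for $1\le\nu\le a$. Put $\varepsilon:=t_1\cdots t_M$.
\item[3)] Let $\bm x_1,\dots,\bm x_r,\bm w$ be $a$-tuples of variables, and $y_1,\dots,y_r,z_1,\dots,z_r$ further variables. For $1\le i\le r$ define the quadratic forms
\[
G_i:=\sum_{j=1}^r\theta_j\,q_i(\bm x_j)+\varepsilon\,\langle\bm x_i,\bm w\rangle+\sum_{\nu=1}^a\kappa_\nu w_\nu^2,\qquad R_i:=\rho_iy_i^2+\rho'_iz_i^2 ,
\]
where $\langle\ ,\ \rangle$ is the standard scalar product.
\item[4)] Let $X$ be the affine $F'$-scheme defined by $G_i+R_i=0$ and $R_i\neq0$ for all $i$. It is a product of $r$ smooth affine conics over the non-empty open set $G_1\cdots G_r\ne0$ in the space of the $(\bm x_j)_j,\bm w$. Hence $X$ is geometrically integral, of dimension $m:=ra+a+r$.
\end{itemize}
\end{notations}

\begin{proposition}\label{gadget}
In the above notation, the following are equivalent:
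\begin{itemize}
\item[\rm i)] $\bm q$ has a non-trivial zero over $F$.
\item[\rm ii)] $F'(X)$ is purely transcendental over $F'$.
\end{itemize}
\end{proposition}

\begin{proof}
To i) $\Rightarrow$ ii): Let $\bm c\in F^a$ be a non-trivial zero. Choose a complement of $F\bm c$ in $F^a$, and write $\bm x_j=\lambda_j\bm c+\bm h_j$ with $\bm h_j$ in that complement. If $b_i$ is the polar form of $q_i$, then $q_i(\bm x_j)=q_i(\bm h_j)+\lambda_j\,b_i(\bm c,\bm h_j)$. So the equations $G_i+R_i=0$ form an inhomogeneous linear system for $\lambda_1,\dots,\lambda_r$. Its matrix is
\[
\big(\theta_j\,b_i(\bm c,\bm h_j)\big)_{i,j}+\varepsilon\,\langle\bm c,\bm w\rangle\,I_r .
\]
The determinant $\Delta$ is a non-zero polynomial, as one sees by putting all $\bm h_j=0$. Hence the open subscheme $\Delta\ne0$ of $X$ is isomorphic to the non-empty open set $\Delta R_1\cdots R_r\neq0$ in the affine space with coordinates $(\bm h_j)_j,\bm w,(y_i)_i,(z_i)_i$.

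\smallskip
To ii) $\Rightarrow$ i): A purely transcendental extension of $F'$ has a valuation which is trivial on $F'$ and has residue field $F'$. Divide the coordinate functions of $X$ by one of smallest value, and take residues. Since the equations are homogeneous, we obtain a non-trivial solution of $G_i+R_i=0$, $1\le i\le r$, over $F'$. We denote it by the same letters as the variables.

Let $v(\bm x_j)$ be the least value of a coordinate of $\bm x_j$. Let $\gamma$ be the minimum of the quantities
\[
v(\theta_j)+2v(\bm x_j),\qquad v(\kappa_\nu w_\nu^2),\qquad v(\rho_iy_i^2),\qquad v(\rho'_iz_i^2).
\]
The finite ones among these lie in distinct classes modulo $2\Z^M$. So $\gamma$ is attained by exactly one of them. The mixed terms have value $>\gamma$, because
\[
2\,v(\varepsilon\,x_{i\nu}w_\nu)\ \ge\ 2v(\varepsilon)+\big(\gamma-v(\theta_i)\big)+\big(\gamma-v(\kappa_\nu)\big)\ >\ 2\gamma .
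\]
If $\gamma$ were attained by one of $\kappa_\nu w_\nu^2$, $\rho_iy_i^2$, $\rho'_iz_i^2$, then an equation containing that term would have a unique term of least value, which is impossible. Hence $\gamma=v(\theta_j)+2v(\bm x_j)$ for some $j$. In each equation $G_i+R_i=0$, all the terms other than $\theta_jq_i(\bm x_j)$ have value $>\gamma$. Therefore $v\big(q_i(\bm x_j)\big)>2v(\bm x_j)$ for all $i$. Divide $\bm x_j$ by a coordinate of least value and take residues. The result is a non-trivial zero of $\bm q$ over $F$.
\end{proof}

\begin{recipe}\label{recipe}
Let $\Sigma\subset\R^n$ be $\sigma$-semialgebraic. We construct a family as follows.
\begin{itemize}
\item[1)] Take the system $\bm q$ of Theorem~\ref{quadthm} for $F=\R(A_0)$.
\item[2)] For $s\in\R^n$ let $X_s$ be the $F'$-variety attached to $\bm q_s$ in Notations/Remarks~\ref{nota2}. Here $F'=\R(A_1)$ is the function field of the abelian variety $A_1:=A_0\times E^M$.
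\item[3)] Put $\clK_s:=F'(X_s)$ and $L:=\R(A_1\times\PP^m)$.
\end{itemize}
The $\clK_s$ form a family in the sense of the Introduction. Indeed, choose an affine open $U\subset A_1$ on which the coefficients of $\bm q$, viewed as a polynomial in $s$, are regular, and on which the $t_l$ are units. The equations of $X_s$, with one more variable inverting $R_1\cdots R_r$, are polynomial in $s$. For each $s$ they define a product of smooth affine conics over a non-empty open subset of $U\times\Aff^{ra+a}$. This is a geometrically integral affine variety with function field $\clK_s$. If $\Sigma$ is listable, all these data are defined over $\Q$.
\end{recipe}

\section{Proof of the Main Theorem}

We first note that an isomorphism of real function fields is $\R$-linear. In such a field, $\R$ is the set of all $f$ for which $f^2$ is an $N$-th power for every $N\ge1$, because a non-constant function has a zero of finite order along some prime divisor. So an isomorphism maps $\R$ onto $\R$, and the only automorphism of $\R$ is the identity.

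\medskip
\noindent A) \emph{The implications {\rm ii)} $\Rightarrow$ {\rm i)} and {\rm iii)} $\Rightarrow$ {\rm i)}}

\smallskip
Let $k\subset\R$ be the field generated by the finitely many real coefficients of the data. In case ii), let $\Sigma_e$ be the set of $s\in\R^n$ for which the existential formula has witnesses whose numerators and denominators have degree $\le e$. In case iii), fix an affine model of $L$, whose coefficients we include in the data. Let $\Sigma_e$ be the set of $s$ for which there are mutually inverse rational maps between the two affine varieties, given by quotients of real polynomials of degree $\le e$. That two such maps are defined and mutually inverse on dense open sets can be checked on complex points, by a first-order condition on their coefficients.

In both cases $\Sigma_e$ is first-order definable in $\R$ with parameters in $k$. By the Tarski--Seidenberg theorem it is semialgebraic over $k$, and $\Sigma=\bigcup_e\Sigma_e$. If $k=\Q$, quantifier elimination computes $\Sigma_e$ from $e$, so $\Sigma$ is listable.

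\medskip
\noindent B) \emph{The implication {\rm i)} $\Rightarrow$ {\rm ii)}}

\smallskip
The constants are Diophantine in $\R(x,y)$. Namely, $s\in\R(x,y)$ lies in $\R$ if and only if there are $a,b\in\R(x,y)$ with $a^4+b^4=1$ and $s=a(1+s^2)$. Having a non-trivial zero is an existential condition on $\bm q_s$. So ii) follows from Theorem~\ref{quadthm}, with parameters in $\Q(x,y)$ if $\Sigma$ is listable.

\medskip
\noindent C) \emph{The implication {\rm i)} $\Rightarrow$ {\rm iii)}}

\smallskip
Let $(\clK_s)$ and $L$ be as in Recipe~\ref{recipe}. If $s\in\Sigma$, then by Theorem~\ref{quadthm} and Proposition~\ref{gadget} the field $\clK_s$ is purely transcendental of degree $m$ over $F'=\R(A_1)$. Hence $\clK_s\cong L$.

Conversely, let $\varphi:\clK_s\to L$ be an isomorphism. Its restriction to $F'$ corresponds to a dominant rational map from $A_1\times\PP^m$ to $A_1$. An abelian variety contains no rational curves, so this map factors through the first projection. That is, $\varphi(F')\subset F'$. Comparing transcendence degrees, $F'$ is algebraic over $\varphi(F')$. But $F'$ is algebraically closed in $\clK_s$, since $X_s$ is geometrically integral. So $\varphi(F')$ is algebraically closed in $L$, and $\varphi(F')=F'$. Thus $\clK_s$ is purely transcendental over its subfield $F'$. By Proposition~\ref{gadget}, the system $\bm q_s$ has a non-trivial zero over $\R(A_0)$, and $s\in\Sigma$ by Theorem~\ref{quadthm}.

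If $\Sigma$ is listable, the family and $L$ are defined over $\Q$. This completes the proof of the Main Theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The set of real algebraic numbers is the union of the zero sets of the non-zero integer polynomials, so it is listable. Every subset of $\Q$ is a countable union of points defined over $\Q$, and it is listable if it is recursively enumerable.
\end{proof}

\begin{remark}\label{complex}
1) Over $K_0(\sqrt{-1})$ the system $\bm q_s$ always has a non-trivial zero, namely $\mu_\nu=0$ for all $\nu$ and $(\sigma_1,\dots,\sigma_4)=(1,\sqrt{-1},0,0)$. By Proposition~\ref{gadget}, we have $\clK_s\otimes_\R\C\cong L\otimes_\R\C$ for every $s$. So all the $\clK_s$ are real forms of one complex function field.

2) Take the family of Corollary~\ref{cor},~2), and let $s$ be algebraic. The existence of a birational map of given degree is a first-order condition, so the isomorphism $\clK_s\cong L$ can be defined over the real closure of $\Q$. Over that field, therefore, all the members of the family are birational to each other. Nevertheless the degrees of the birational maps to $L$ are unbounded on every interval, since each set $\Sigma_e$ of part A) is a semialgebraic set of algebraic numbers, hence finite.
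\end{remark}

\bigskip
\centerline{\textsc{References}}
\smallskip

{\footnotesize
\begin{itemize}
\item[{[BDD]}] Becher, K.~J., Daans, N. and Dittmann, Ph., \emph{Uniform existential definitions of valuations in function fields in one variable}, arXiv:2311.06044.
\item[{[B-L]}] Bernstein, D.~J. and Lange, T., \emph{Faster addition and doubling on elliptic curves}, ASIACRYPT 2007, LNCS \textbf{4833}, 29--50.
\item[{[BSS]}] Blum, L., Shub, M. and Smale, S., \emph{On a theory of computation and complexity over the real numbers}, Bull. AMS \textbf{21} (1989), 1--46.
\item[{[BCR]}] Bochnak, J., Coste, M. and Roy, M.-F., Real Algebraic Geometry, Springer 1998.
\item[{[BBB]}] Bogomolov, F., B\"ohning, Ch. and Graf von Bothmer, H.-Ch., \emph{Birationally isotrivial fiber spaces}, European J. Math. \textbf{2} (2016), 45--54.
\item[{[Da]}] Daans, N., \emph{Existentially defining valuations in function fields over large fields}, arXiv:2512.04896.
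\item[{[D-F]}] Dembner, S. and Franklin, C., \emph{$\C(t)$ has the strict order property}, arXiv:2611.30227.
\item[{[Dm]}] Demeyer, J., \emph{Diophantine sets of polynomials over number fields}, Proc. AMS \textbf{138} (2010), 2715--2728.
\item[{[De]}] Denef, J., \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. AMS \textbf{242} (1978), 391--399.
\item[{[D-P]}] Dittmann, Ph. and Pop, F., \emph{Characterizing finitely generated fields by a single field axiom}, Annals of Math. \textbf{198} (2023), 1203--1227.
\item[{[Du]}] Duret, J.-L., \emph{Sur la th\'eorie \'el\'ementaire des corps de fonctions}, J. Symbolic Logic \textbf{51} (1986), 948--956.
\item[{[Fe]}] Fehm, A., \emph{Existential definability in $\mathbb F_p(t)$}, arXiv:2612.11560.
\item[{[HPT]}] Hassett, B., Pirutka, A. and Tschinkel, Yu., \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.
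\item[{[K-R]}] Kim, K.~H. and Roush, F.~W., \emph{Diophantine undecidability of $\C(t_1,t_2)$}, J. Algebra \textbf{150} (1992), 35--44.
\item[{[Ko]}] Koll\'ar, J., \emph{Diophantine subsets of function fields of curves}, Algebra \& Number Theory \textbf{2} (2008), 299--311.
\item[{[K-T]}] Kontsevich, M. and Tschinkel, Yu., \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.
\item[{[Ma]}] Matiyasevich, Yu., Hilbert's Tenth Problem, MIT Press 1993.
\item[{[Mi]}] Michaux, Ch., \emph{Ordered rings over which output sets are recursively enumerable sets}, Proc. AMS \textbf{112} (1991), 569--575.
\item[{[Mn]}] Minsky, M., Computation: Finite and Infinite Machines, Prentice-Hall 1967.
\item[{[Pf]}] Pfister, A., \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. \textbf{4} (1967), 229--237.
\item[{[Po]}] Poonen, B., \emph{Undecidable problems: a sampler}, in: Interpreting G\"odel, Cambridge Univ. Press 2014, 211--241.
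\item[{[P]}] Pop, F., \emph{Distinguishing every finitely generated field of characteristic $\neq2$ by a single field axiom}, arXiv:1809.00440.
\item[{[Ru]}] Rumely, R., \emph{Undecidability and definability for the theory of global fields}, Trans. AMS \textbf{262} (1980), 195--217.
\end{itemize}}

\end{document}
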